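\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{conv}[subsubsection]{Convention}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\RG}{\R_{res\Gamma}}
\newcommand{\bh}{\mathbf h}\newcommand{\ff}{\mathbf f}
\newcommand{\BB}{\mathbf B}\newcommand{\II}{\mathbf I}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}

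\title[The Gamma function and Wilkie's conjecture]{B\'ezout bounds for the Gamma function and Wilkie's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Wilkie's conjecture for the structure generated by the restrictions of Euler's Gamma function to compact discs. The transcendental part of a definable set, of any dimension, contains $(g\log H)^{O(1)}$ algebraic points of degree at most $g$ and height at most $H$, uniformly in definable families. We also prove that this structure is sharply o-minimal.

Both results come from a B\'ezout theorem: polynomial equations of degree $d$ in Gamma functions, their derivatives and exponentials have $d^{O(1)}$ isolated solutions in a bounded set. We deduce it from an Ax--Schanuel theorem for \emph{approximate} relations, which we prove using the Stokes phenomenon of Stirling's series.
\end{abstract}

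\maketitle

\section{Introduction}

This section is informal. The definitions and exact statements are collected in section 2.

By the Pila--Wilkie theorem \cite{PW}, a set definable in an o-minimal expansion of the real field has $H^{o(1)}$ rational points of height at most $H$ outside its algebraic part. Nothing better holds in $\R_{an}$, but one expects the bound $(\log H)^{O(1)}$ for sets built from classical functions. Wilkie conjectured this for $\R_{\exp}$, and his name is attached to the same assertion for other structures.

Cluckers, Pila and Wilkie \cite{CPW} carried out the first step of the natural induction throughout $\R_{an}$. Their quasi-parameterizations place the rational points on boundedly many hypersurfaces of degree $(\log H)^{O(1)}$. To go on, one must control the intersection of a fixed definable set with a variety whose degree grows with $H$, and they singled this out as the main problem. It was solved for restricted elementary functions by Binyamini and Novikov \cite{BN}, and for restricted Pfaffian functions by Binyamini, Novikov and Zak \cite{BNZ}, who deduced the original conjecture. See also \cite{BCN}. In these works the polynomial dependence on the degree comes from Khovanskii's theory \cite{Kh}, and so from differential equations.

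By H\"older's theorem, the Gamma function satisfies no algebraic differential equation. Polylogarithmic bounds are known for its graph (Besson \cite{Be}, Boxall and Jones \cite{BJ}, following Masser's work on $\zeta$ \cite{Ma}). They rest on growth estimates in one variable, and growth alone does not bound the number of solutions of a system \cite{CS}. Binyamini, Carmon and Novikov \cite{BCN} mention the structure generated by the restricted Gamma function as one which is conjecturally sharply o-minimal, but which may lack the ``sharp derivatives'' required in \cite{BNZ}.

We prove a polynomial B\'ezout bound for this structure in any number of variables. It gives quasi-parameterizations of polynomial size for intersections with varieties of arbitrary degree, so the induction can be completed. It also gives sharp o-minimality.

Here is an outline of the proof. One may replace $\Gamma$ by $h=(\log\Gamma)''$. If a system has too many solutions, then one of its equations is extremely small along part of the curve defined by the others. There are legitimate reasons for this: a variable may be almost constant, or the curve may lie close to the locus of a functional equation. In section 4 we remove both, using quasi-parameterization for the first and divided differences for the second. What remains is an approximate differential relation between functions $h(z_j+\beta)$.

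In section 5 we exclude such relations. We transport the relation along the curve to a place where some variables are large and almost proportional. There $h$ has two determinations, which differ by a series in $e^{\pm2\pi i z_j}$. An argument in the manner of Watson's lemma shows that both determinations satisfy the relation with an error much smaller than their difference. Since infinitely many frequencies occur in the series, this is impossible.

The use of differential forms follows Ax \cite{Ax}. The principle that Stokes operators preserve exact algebraic relations is due to Ramis (see \cite{vdPS}). For exact relations involving $\Gamma$ see \cite{DP} and \cite{EPZ}, whose results we do not use. Our proof takes place in an ultrapower and gives no explicit exponents. It does not cover the unrestricted Gamma function or the Riemann zeta function.

\section{Precise statements}

\subsection{B\'ezout bounds}

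\begin{conv}
Let $\RG$ be the expansion of the real field by the real and imaginary parts of the entire function $1/\Gamma$, restricted to the discs $|z|\le m$ for $m=1,2,\dots$. Definable means definable in $\RG$ with parameters. By the reflection formula, the complex exponential is definable on every bounded disc.
\end{conv}

\begin{defn}
A \emph{$\Gamma$-tuple} on $\C^n$ is a finite tuple $\ff$ consisting of the coordinates and of functions $e^{\ell}$ and $(1/\Gamma)^{(r)}\circ\ell$, with $\ell$ affine and $r\ge0$. An \emph{$\ff$-set of degree $d$} is the set of common zeros of some functions $P(\ff)$, where the $P$ are complex polynomials of degree at most $d$.
\end{defn}

\begin{thm}[The B\'ezout theorem]\label{bez}
Let $\ff$ be a $\Gamma$-tuple on $\C^n$ and let $B\subset\C^n$ be bounded. There is $c=c(\ff,B)$ such that every $\ff$-set of degree $d\ge2$ has at most $d^c$ isolated points in $B$.
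\end{thm}

Following \cite{BNZ}, a structure is \emph{sharply o-minimal} if its definable sets are exhausted by classes $\Omega_{F,D}$, increasing in both indices, with the following properties. Complements, projections and products with $\R$ raise $F$ by one. Unions add the values of $D$, and intersections do the same while raising $F$ by one. The zero set of $P\in\R[x_1,\dots,x_n]$ lies in $\Omega_{n,\deg P}$. Finally, for fixed $F$, the number of components of a subset of $\R$ in $\Omega_{F,D}$ is bounded by a polynomial in $D$.

\begin{thm}\label{sharp}
The structure $\RG$ is sharply o-minimal.
\end{thm}

\subsection{Quasi-parameterization}

We use a local, quantitative version of the notion introduced in \cite{CPW}. For an analytic set $Z$, let $Z_k$ be the union of its components of dimension $k$.

\begin{defn}
A \emph{$k$-dimensional quasi-parameterization} of $Z\subset\C^m$ at $a$, of \emph{size} $\nu\ge2$, consists of an orthogonal projection $\pi:\C^m\to\C^k$ and functions $p_1(T,u),\dots,p_m(T,u)$, holomorphic for $\|u\|<1/\nu$. Each $p_i$ is a monic polynomial in $T$ of degree at most $\nu$ with all roots in $|T|\le1$, and
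$$p_i(x_i-a_i,\pi(x-a))=0\qquad(x\in Z,\ \|x-a\|<1/\nu).$$
\end{defn}

\begin{thm}[The quasi-parameterization theorem]\label{qp}
Let $\ff$ and $B$ be as in \ref{bez}. There is $c$ such that, for every $\ff$-set $Z$ of degree $d\ge2$ and every $k$, the set $Z_k$ has a $k$-dimensional quasi-parameterization of size at most $d^c$ at each point of $B$.
\end{thm}

\subsection{Diophantine applications}

For $X\subset\R^n$, let $X^{\rm alg}$ be the union of the connected, positive dimensional semi-algebraic subsets of $X$, and put $X^{\rm trans}=X\setminus X^{\rm alg}$. Let $X(g,H)$ be the set of $x\in X$ such that $[\Q(x):\Q]\le g$ and each coordinate has absolute multiplicative height at most $H$.

\begin{thm}[Wilkie's conjecture for $\RG$]\label{count}
Let $\mathcal X=\{X_t:t\in T\}$ be a definable family of subsets of $\R^n$. There are $C$ and $c$, depending only on $\mathcal X$, such that for all $t\in T$, $g\ge1$ and $H\ge e$,
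$$\#X_t^{\rm trans}(g,H)\le C(g\log H)^c.$$
\end{thm}

Compositions and projections are allowed. For instance, the theorem applies to the surface $\{(\Gamma(x),\Gamma(y),\Gamma(x\Gamma(y))):x,y\in[2,3]\}$, with no arithmetic condition on $x$ and $y$.

In section 3 we deduce \ref{qp}, \ref{count} and \ref{sharp} from \ref{bez}. Sections 4 and 5 contain the proof of \ref{bez}.

\section{Proofs of the applications}

\subsection{Some preliminaries, and the proof of \ref{qp}}\label{prelim}

By Wirtinger's formula, the $2k$-dimensional volume of $Z_k$ is the sum of the volumes of its projections to the coordinate $k$-planes, counted with multiplicity. In almost every fibre of such a projection, the points of $Z_k$ are isolated points of the fibre of $Z$. So a bound for isolated points gives a bound for the volume. Theorem \ref{qp} therefore follows from \ref{bez} and the next lemma, whose proof adapts the construction of Weierstrass polydiscs in \cite{BN}.

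\begin{lem}\label{weier}
Let $Z$ be a closed analytic subset of the unit ball of $\C^m$, of pure dimension $k$ and volume at most $V$, where $V\ge2$. There are $\nu\le V^{c(m)}$, an orthogonal projection $\pi$ and an open subset $U$ of the ball containing $\{\|x\|<1/\nu\}$, such that $\pi:Z\cap U\to\{\|u\|<1/\nu\}\subset\C^k$ is proper, of degree at most $\nu$. In particular $Z$ has a $k$-dimensional quasi-parameterization of size $\nu$ at $0$.
\end{lem}

\begin{proof}
Suppose $k<m$. By Lelong's lower bound for volumes, $Z'=Z\cap\{\|x\|\le3/4\}$ is covered by $O(V\epsilon^{-2k})$ balls of radius $\epsilon$. Hence the $\epsilon$-neighbourhood of $\{e^{i\theta}x:x\in Z',\ \theta\in\R\}$ has volume $O(V\epsilon)$. If $\epsilon$ is a small multiple of $1/V$, it misses some $p$ with $1/4<\|p\|<1/2$.

Consider the product of the disc $\{\lambda p:|\lambda|<1\}$ with the $\epsilon$-ball in $p^\perp$. The part of $Z$ in this product projects properly to the ball. Its image is analytic, of pure dimension $k$ or empty, and has volume at most $V$. Rescale and repeat until the dimension is $k$. The degree is at most $V$ divided by the volume of the last ball. For $p_i$ take the product of $T-x_i$ over the fibre.
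\end{proof}

Write $\|P\|$ for the sum of the moduli of the coefficients of a polynomial $P$. The reduction in the next proof is that of \cite[3.4]{CPW}.

\begin{lem}\label{interp}
Let $Z\subset\C^m$ have a $k$-dimensional quasi-parameterization of size $\nu$ at $0$, and let $1\le D\le T$ be integers. There is a linear map $\cT$ from the polynomials of degree at most $D$ to some $\C^N$, with $N\le\nu^mT^k$, such that $\|\cT P\|_1\le e^{O(\nu T)}\|P\|$ and
$$|P(x)|\le\|\cT P\|_1+e^{O(\nu D)}(\nu\|x\|)^T\|P\|\qquad(x\in Z,\ \nu\|x\|\le1/2).$$
The implied constants depend only on $m$.
\end{lem}

\begin{proof}
The coefficients of the $p_i$ are bounded by $2^\nu$. Reduction modulo the $p_i$ gives $P(x)=\sum x^\alpha c_\alpha(\pi x)$ on $Z$, with at most $\nu^m$ terms. The $c_\alpha$ are holomorphic on $\|u\|<1/\nu$, linear in $P$, and bounded by $e^{O(\nu D)}\|P\|$. Let $\cT P$ list their Taylor coefficients of order less than $T$, and apply Cauchy's inequalities.
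\end{proof}

\subsection{Proof of \ref{count}}

Using the maps $x_i\mapsto1/x_i$, and a semi-algebraic change of parameters, we may assume that the total space of the family is bounded. We apply Gabrielov's theorem of the complement for algebras closed under differentiation, with the stratification and fibre cutting lemmas of the same paper \cite{Ga}. They show that a bounded definable set is a finite union of sets $\varpi(Y)$ of the following kind. The set $Y$ is bounded and relatively open in $\{F_1=\dots=F_l=0\}\subset\R^m$. The $F_i$ are real valued polynomials in a $\Gamma$-tuple, with independent differentials on $Y$. The coordinate projection $\varpi$ is an immersion on $Y$. We may assume that the total space is one such $\varpi(Y)$.

Put $\lambda=2g\log H$. Let $V\subset\C^n$ be irreducible, of dimension $p\ge1$ and degree $\lambda^{O(1)}$. We show that $X_t^{\rm trans}(g,H)\cap V$ lies in a proper subvariety of $V$ of degree $\lambda^{O(1)}$. The theorem follows by starting with $V=\C^n$ and repeating on components at most $n$ times.

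If $V\ne\overline V$, use $V\cap\overline V$. So let $V$ be real. We may discard its singular locus. Put
$$Z=\{y\in\C^m:F(y)=0,\ \varpi(y)\in\{t\}\times V\}.$$
Let $x\in X_t$ be a smooth point of $V$, and let $y\in Y$ lie over $(t,x)$. Near $y$, the map $\varpi$ embeds the complex manifold $\{F=0\}$. Thus $\dim_yZ\le p$, and in case of equality the image contains the germ of $\{t\}\times V$. The embedding commutes with conjugation, so the real points of $V$ near $x$ then lie in $X_t$, and $x\in X_t^{\rm alg}$. Hence the points to be counted lift to sets $Z_k$ with $k<p$.

By \ref{qp} it suffices to treat one of $\lambda^{O(1)}$ balls of radius $1/2\nu$, at whose centre $Z_k$ has a quasi-parameterization of size $\nu=\lambda^{O(1)}$. We use the box principle, as in \cite{Wi}. Choose $p$ coordinates which are algebraically independent on $V$. Consider the polynomials in them of degree at most $D$ with integer coefficients in $[0,2^D]$. There are at least $2^{D^{p+1}/p!}$ of these.

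Apply \ref{interp} at the centre of the ball, with $T=[C(\nu+\lambda)D]$ and $C$ a large constant. The images of our polynomials under $\cT$ are covered by $\exp O(\nu^{m+1}T^{k+1})$ sets of diameter $2^{-T}$. Since $k+1\le p$, for some $D=\lambda^{O(1)}$ two images fall in the same set. The difference $P\neq0$ of the two polynomials satisfies $|P|\le2^{-T/2}$ on our piece of $Z_k$. By Liouville's inequality, a nonzero value of $P$ at a point of $X_t(g,H)$ has modulus at least $(\|P\|H^{pD})^{-g}\ge e^{-O(\lambda D)}$. For $C$ large, $P$ therefore vanishes at all the points in question. It does not vanish on $V$. \qed

\subsection{Proof of \ref{sharp}}

Let $\cA$ be an algebra of real analytic functions on an open box $U\subset\R^n$, containing the coordinates and closed under differentiation. Say that $\cA$ has the \emph{B\'ezout property} if, for each finite tuple $\ff$ from $\cA$ and each $m$, a system of $n+m$ equations $P_i(\ff(x),u)=0$ of degree at most $d$ has $d^{O(1)}$ nonsingular solutions in $U\times\R^m$. By scaling, it suffices to count those with $\|u\|\le1$. The next lemma is Khovanskii's argument \cite{Kh}.

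\begin{lem}\label{khov}
If $\cA$ has the B\'ezout property and contains the partial derivatives of $f$, then $\cA[f]$ has the B\'ezout property.
\end{lem}

\begin{proof}
Take finitely many nonsingular solutions. Replace $f$ by a new variable $v$, and perturb the constant terms so that the equations define a nonsingular curve. Choose a compact box which contains the solutions and whose faces are transverse to the curve. The solutions are simple zeros of $v-f(x)$ on the curve. The derivative $J$ of $v-f(x)$ along the tangent field given by the Jacobian minors has degree $O(d)$ in $u$, $v$ and a fixed tuple from $\cA$. Between two consecutive solutions $J$ takes both signs. So the number of solutions is at most the number of intersections of the curve with the faces and with $\{J=\epsilon\}$, for a small regular value $\epsilon$.
\end{proof}

By \ref{bez}, the real valued polynomials in $\Gamma$-tuples have the B\'ezout property on bounded boxes. On an orthant we may adjoin the $1/x_i$, and then the $\log|x_i|$. Hence the bound persists if we allow a fixed number of powers $x_i^N$, with $N$ arbitrary, each counted as having degree one.

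Take the smallest filtration which has the closure properties in the definition and contains the $m$th generator of $\RG$ in $\Omega_{m+4,1}$. Fix $F$; implied constants may depend on it. Identify $\R$ with $(-1,1)$ by $s\mapsto s/(1-s^2)$. A set in $\Omega_{F,D}$ is then built from $O(D)$ sets $\{x\in[-1,1]^n:P(\ff(x))=0\}$ of degree $O(D)$, with $\ff$ fixed, by $O(1)$ layers of unions, complements, projections and products with $[-1,1]$.

Each set in this construction has the form
\begin{equation}\label{form}
\{x\in[-1,1]^n:f(x,c)\le0\text{ for some }c\in(0,1]\},
\end{equation}
with $f$ locally Lipschitz and subanalytic. For the initial sets take $f=P(\ff)^2$. For unions and projections take minima. For a complement take
$$\max_{0\le\epsilon\le1}\big(c\epsilon^N-f(x,\epsilon)\big)$$
with $N$ large. This works because the orders of vanishing at $0$ in a globally subanalytic family of nonzero germs take finitely many values \cite{Mi}.

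Call a set \emph{simple} if it is a union of $D^{O(1)}$ linear images of sets $\{x\in[-1,1]^{O(1)}:P=0\}$, where $P$ has degree $D^{O(1)}$ in a fixed $\Gamma$-tuple and $O(1)$ powers. A simple set has $D^{O(1)}$ components. This is Milnor's argument: count the critical points of a generic linear function on a small regular level of $P^2+\sum(x_i^2+u_i^2-1)^2$.

An \emph{envelope} of $f$ is a simple set $\Lambda$ of triples $(x,v,p)$ with two properties. First, for $x$ near the unit cube, it contains $(x,f(x),p)$ whenever $p$ is in the generalized gradient $\partial f(x)$ of \cite{Cl}. Second, $dv=p\cdot dx$ on every subanalytic $C^1$ arc in $\Lambda$. (Compare the conservative fields of \cite{BP}.) By Carath\'eodory's theorem and definable choice, taking the convex hull in $p$ over each $(x,v)$ preserves simplicity and the second property.

All our functions have envelopes. For $P(\ff)^2$ use the graph of its $1$-jet. Changing sign and adding $c\epsilon^N$ cause no difficulty. For a minimum of finitely many functions take the convex hull of the union. Now let $f_1(x)=\max_{a\le y\le b}f(x,y)$; minima are similar. If $f_1$ is differentiable at $x$ and $y$ is a maximizer, then $(\nabla f_1(x),p_y)\in\partial f(x,y)$ for some $p_y$ with $(y-a)(y-b)p_y=0$. So impose this equation on $\Lambda$, forget $y$ and $p_y$, and take the convex hull.

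Finally, suppose that \eqref{form} is a subset of the line with $l$ components. Choose points $x_1<\dots<x_l$ in them. For small $c_0>0$ the function $f_1(x)=\min_{c_0\le c\le1}f(x,c)$ is at most $0$ at each $x_i$, and is positive somewhere in each $(x_i,x_{i+1})$. So $f_1(x)-p_0x$ has at least $l-1$ local maxima for all small $p_0$. An envelope of $f_1$ has dimension at most one, since $dv-p\,dx$ is a contact form. Its slice $p=p_0$ is therefore finite for generic $p_0$, and it is simple. Thus $l\le D^{O(1)}$. \qed

\section{Proof of the B\'ezout theorem}

In this section we prove \ref{bez}, assuming the independence theorem \ref{indep}. From section 3 we use only the remark on volumes and Lemmas \ref{weier}, \ref{interp} and \ref{khov}.

\subsection{Orders of magnitude}

We work in a nonprincipal ultrapower of the standard universe and fix an infinite integer $d$. Functions and varieties are internal, and classical theorems are used by transfer. Numbers of variables, lengths of tuples, orders of derivatives and implied constants are standard, and $o(1)$ denotes an infinitesimal.

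A number $x$ is \emph{moderate} if $|x|\le d^{O(1)}$, and \emph{huge} otherwise. It is \emph{tempered} if $|x|\le e^A$ for a moderate $A$, and \emph{negligible} if $|x|\le e^{-M}$ for a huge $M>0$. An internal set of moderate (or negligible) numbers has a moderate (or negligible) bound. Write $R\lll L$ if $R^k<L$ for every standard $k$. For each huge $M>0$ there is a huge tempered $L\lll M$.

A polynomial or variety is \emph{moderate} if its degree is. There is no condition on the coefficients. In standard dimension, elimination and stratification preserve moderation. By Gelfond's inequality, $\|\cdot\|$ is multiplicative up to tempered factors on products of moderate degree.

A \emph{tempered function} is a holomorphic function of $t$ with tempered supremum, on a disc $\D$ of non-negligible, tempered radius. We write $f\approx0$ if $f$ is negligible on the concentric disc $\frac12\D$. We call $f$ \emph{constant} if $f\approx c$ for a number $c$. To \emph{shrink} $\D$ is to replace it by a disc of non-negligible radius in $\frac12\D$.

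We use Cartan's lemma in the following form. Suppose $|f|\le e^A$ on $\D$ and $\sup_{\frac12\D}|f|\ge e^{-A}$, with $A\ge1$, and let $0<\rho<\frac12$. Then $|f|\ge\rho^{O(A)}$ on $\frac12\D$ outside finitely many discs of total relative radius $\rho$. So a tempered function which is negligible on a subset of $\frac12\D$ of non-negligible area is $\approx0$. In particular, shrinking does not affect $\approx$. If $f\not\approx0$, then $1/f$ is tempered after shrinking.

\subsection{Approximate algebraic dependence}

A tuple $g$ of tempered functions is \emph{dependent} if $P(g)\approx0$ for some moderate $P$ with $\|P\|=1$. A \emph{Nash function} is a holomorphic algebraic function of moderate degree, with tempered supremum, on a ball of non-negligible radius. When we write $\phi(g)$, it is understood that $g$ maps into the concentric half ball.

\begin{lem}\label{cont}
Let $P(u,T)\ne0$ be moderate. There are a moderate number $A$ and a moderate polynomial $\Delta(u)$ of norm $1$ with the following property. For $\Lambda\ge1$, along any path in $\{\|u\|\le e^\Lambda,\ |\Delta|\ge e^{-\Lambda}\}$, the distinct roots $\phi(u)$ of $P$ continue analytically and remain distinct. Unless $\phi\equiv0$, the quantity $\log|\phi|$ changes by at most $A\Lambda$.
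\end{lem}

\begin{proof}
We may assume that $P=\sum a_i(u)T^i$ is squarefree and $a_0\ne0$. Let $\Delta$ be the normalized product of the discriminant and the nonzero $a_i$. In the given region $\log|a_i|-\log\|a_i\|$ is bounded by a moderate multiple of $\Lambda$. At a root, the two largest terms $|a_i\phi^i|$ differ by a moderate factor. So $\log|\phi|$ is within a moderate multiple of $\Lambda$ of one of the numbers $(\log\|a_j\|-\log\|a_i\|)/(i-j)$. There are moderately many of these, and $\log|\phi|$ is continuous along the path.
\end{proof}

\begin{lem}\label{nash}
Let $g$ be independent.

\textup{(a)} If $(g,f)$ is dependent then, after shrinking, $f\approx\phi(g)$ for a Nash function $\phi$.

\textup{(b)} If $\phi$ is Nash and $\phi(g)\approx0$, then $\partial_i\phi(g)\approx0$ for all $i$.
\end{lem}

\begin{proof}
(a) Let $P(g,f)\approx0$ with $\|P\|=1$. Some coefficient of $P(g,T)$ is $\not\approx0$, and so is $\Delta(g)$. Shrink so that this coefficient has tempered inverse, and $g$ maps into half of a ball of non-negligible radius on which $1/\Delta$ is tempered. For each $t$, the number $f(t)$ is negligibly close to a root of $P(g(t),T)$. One root $\phi$ serves on a set of non-negligible area. It is tempered on the ball by \ref{cont}, so $f\approx\phi(g)$.

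(b) Apply \ref{cont} to an equation for $\phi$, and choose $t_0\in\frac12\D$ with $\Delta(g(t_0))$ non-negligible. Then $\phi$ is negligible on a ball of non-negligible radius about $g(t_0)$. Now use Cauchy's inequalities.
\end{proof}

Start with countably many tempered functions. Shrink along a sequence of discs, adjoining inverses, derivatives, and the functions $\partial^\alpha\phi(g)$ arising from \ref{nash}(a). We obtain a countable differential field $\cK$ of tempered functions modulo $\approx$, inside which \ref{nash}(a) can always be carried out. Any finite amount of data lives on one disc of the sequence.

A \emph{derivation} will mean a map $\partial:\cK\to\cK$ obeying the chain rule for Nash functions. An example is $d/dt$. By \ref{nash}, a derivation can be prescribed arbitrarily on a maximal independent subset $\mathcal B$, and it is then unique. Let $\Omega$ be the $\cK$-space with basis $\delta b$ ($b\in\mathcal B$), and extend $\delta$ to $\cK$ by the chain rule. Derivations are then the linear forms on $\Omega$, and a tuple $g$ is independent if and only if the $\delta g_i$ are linearly independent. Each derivation acts on $\Omega$ by
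$$\nabla_\partial(a\,\delta f)=\partial a\,\delta f+a\,\delta(\partial f).$$
(Take this as the definition for $f\in\mathcal B$. The chain rule gives it for all $f$.) We put $\nabla=\nabla_{d/dt}$.

An \emph{arc} is a tuple $z(t)$ of tempered functions of moderate oscillation. Put
$$w_j=e^{2\pi i(z_j-a_j)},\qquad\eta_j=\delta w_j/w_j-2\pi i\,\delta z_j,$$
where $a$ is a point of the arc. Then $\nabla\eta_j=0$. The following is an approximate form of Ax's theorem.

\begin{lem}\label{ax}
If the $\eta_j$ are linearly dependent, then $m\cdot z$ is constant for some nonzero moderate integer vector $m$.
\end{lem}

\begin{proof}
Applying $\nabla$ to a shortest relation gives $\sum c_j\eta_j=0$ with numbers $c_j$, where $\max|c_j|=1$. Write $z_j\approx Z_j(g)$ and $w_j\approx W_j(g)$ with $g$ independent. The coefficients of
$$\theta=\sum c_j(dW_j/W_j-2\pi i\,dZ_j)$$
are Nash functions which are $\approx0$ on $g$. Let $\Delta$ serve in \ref{cont} for all these functions. Choose $g_0=g(t_0)$ with $\Delta(g_0)$ non-negligible. The coefficients of $\theta$ at $g_0$ are at most $e^{-M}$ with $M$ huge. Fix a huge tempered $\Lambda\lll M$.

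On a complex line through $g_0$, take a disc centred at $g_0$ of radius about $e^\Lambda$. Remove moderately many disjoint discs, of total radius at most $e^{-\Lambda/2}$, so that the remaining domain $U$ is at distance at least $e^{-\Lambda}$ from the zeros of $\Delta$. Our functions continue to a connected covering $\tilde U$ of moderate degree. By \ref{cont}, $|\theta|\le e^{-M/2}$ on $\tilde U$, and $\log|W_j|$ is bounded by a moderate multiple of $\Lambda$.

The homology of $\tilde U$ is generated by loops made of moderately many segments and circular arcs. By B\'ezout's theorem the vector $k$ of winding numbers of the $W_j$ on such a loop is moderate. Integrating $\theta$ shows that $c\cdot k$ is negligible. A nonsingular moderate integer matrix has a moderate inverse. So these vectors $k$, for all the lines together, are orthogonal to one nonzero moderate integer vector $m$.

Thus $\log W^m$ is single valued on each $\tilde U$, and is bounded by $\Lambda^2$. Its elementary symmetric functions are tempered on $U$. By Cauchy's formula they are constant up to negligible errors within a fixed non-negligible distance of $g_0$. There $\log W^m$ stays negligibly close to the roots of a fixed moderate polynomial, so by continuity its oscillation is negligible. Hence $w^m$ is constant, and so is $m\cdot z$.
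\end{proof}

\subsection{The inductive statements}

Let $h(x)=(\log\Gamma)''(x)=\sum_{m\ge0}(x+m)^{-2}$. Put $h_+=h$ and $h_-(x)=-h(1-x)$. The functional equations of $\Gamma$ give
\begin{gather}
h(x+1)=h(x)-x^{-2},\qquad q^2h(qx)=\sum_{l=0}^{q-1}h(x+l/q),\label{fe}\\
h_+(x)-h_-(x)=\frac{\pi^2}{\sin^2\pi x}=-4\pi^2\sum_{k\im x>0}|k|e^{2\pi ikx}.\label{stokes}
\end{gather}
The series is valid off the real axis.

A \emph{system} in the variables $z_1,\dots,z_n$ is given by a standard order $K$ and standard finite sets $B_j$ of moderate numbers, the \emph{shifts}. Its \emph{arguments} are the $z_j+\beta$ with $\beta\in B_j$. Put
$$\bh(z)=\big(h^{(r)}(z_j+\beta):1\le j\le n,\ \beta\in B_j,\ r<K\big).$$
The entries with given $j$ form the $j$th \emph{block}. For signs $\sigma_j$, we write $\bh_\sigma$ when $h_{\sigma_j}$ is used in the $j$th block. The \emph{graph} of the system is the set of $(z,y,w)$ with $y=\bh(z)$ and $w=w(z)$, over the region where all arguments have positive real part. Changing the base point $a$ only rescales $w$.

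\medskip\noindent
$\BB(n)$. \emph{Take a system in at most $n$ variables, a tempered point $a$, and a moderate variety $W$ in the coordinates $(z,y,w)$ and possibly further coordinates. Then the part of $W$ lying over the graph has a moderate number of isolated points with $\|z-a\|\le1$.}

\medskip
An affine function is \emph{special} if it is $z_j-b$ with $b$ tempered, or $z_i-qz_j-b$ with $i\ne j$, $q$ a standard rational and $b$ moderate. An arc, together with sets of shifts, is \emph{separated} if three conditions hold: all arguments have real part at least $1$; no special function is $\approx0$; and no difference of two elements of one $B_j$ is negligibly close to an integer. Put
$$\omega_{j\beta r}=\delta h^{(r)}(z_j+\beta)-h^{(r+1)}(z_j+\beta)\,\delta z_j.$$
Then $\nabla\omega_{j\beta r}=z_j'\,\omega_{j,\beta,r+1}$.

\medskip\noindent
$\II(n)$. \emph{For a separated arc in at most $n$ variables, the forms $\omega_{j\beta r}$ \textup($r=0,1,\dots$\textup) are linearly independent over $\cK$.}

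\begin{thm}[The independence theorem]\label{indep}
$\BB(n-1)$ and $\II(n-1)$ imply $\II(n)$.
\end{thm}

\begin{prop}\label{step}
$\BB(n-1)$ and $\II(n)$ imply $\BB(n)$.
\end{prop}

The statement $\BB(0)$ is the algebraic B\'ezout theorem and $\II(0)$ is empty. So these two results prove $\BB(n)$ for all $n$.

\subsection{Degenerate arcs}

A system is \emph{prepared} along an arc $z(t)$ if all arguments have real part at least $2$ and the following holds. There is a separated arc, called the \emph{core}, consisting of some of the $z_j(t)$ with suitable shifts, such that each nonconstant argument of the system is $\approx$ an argument of the core.

\begin{lem}\label{prep}
Given a system, signs $\sigma$ and an arc, there are nonzero standard integers $q_j$ and a system $\tilde\bh$ in the variables $\tilde z_j=z_j/q_j$, prepared along the arc, such that
$$\bh_\sigma(z)=\mathsf A\tilde\bh(\tilde z)+\cR(\tilde z,\tilde w).$$
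Here $\mathsf A$ is a standard block diagonal matrix, and $\cR$ is a moderate rational map which is regular at $(\tilde z,\tilde w(\tilde z))$ unless some $z_j+\beta$ is an integer. If the elements of each $B_j$ are distinct modulo $\Z$, then $\mathsf A$ is surjective.
\end{lem}

\begin{proof}
Call two nonconstant variables equivalent if a special function $z_i-qz_j-b$ is $\approx0$. Choose the $q_j$ so that equivalent $\tilde z_j$ differ by moderate constants. Choose their signs, one for each class and each constant variable, so that the real parts have a moderate lower bound.

By \eqref{fe} and \eqref{stokes}, $h_\pm(z_j+\beta)$ is the sum of $\pm q_j^{-2}\sum h(\tilde z_j+\tilde\beta)$, for a suitable sign, and a moderate rational function of $\tilde z_j,\tilde w_j$. Here $\tilde\beta$ runs over arbitrary moderate representatives of the $|q_j|$ solutions of $q_j\tilde\beta\equiv\beta$ modulo $\Z$. Choose them so that all arguments have real part at least $2$, and arguments which are $\approx$ modulo $\Z$ are $\approx$. The core has one variable from each class.
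\end{proof}

The next proposition is used both for \ref{step} and for \ref{indep}.

\begin{prop}\label{key}
Assume $\BB(n-1)$. Let a system in $n$ variables be prepared along a nonconstant arc $z^0(t)$ on $\D$, and suppose that the forms $\omega$ of the core are linearly independent. Let $W$ be a moderate variety in the coordinates $(z,y,w)$ and one further coordinate $x$. Let $\Sigma$ be an internal set of pairs $(t,p)$, with $t\in\frac12\D$ and $p=(z,y,w,x)\in W$, each satisfying the following conditions.

\textup{(i)} $z-z^0(t)$ is negligible, $w=w(z)$ and $|x|\le1$.

\textup{(ii)} $y-\bh(z)$ is zero in the blocks of the constant $z^0_j$. For some $\varrho\in(0,1]$, the arguments in the other blocks are at mutual distance at least $\varrho$, and $\varrho^{-k}(y-\bh(z))$ is negligible for every standard $k$.

\textup{(iii)} The subset of $W$ on which $w=w(z)$, and $y-\bh(z)$ has the same value as at $p$, has dimension at most $1$ at $p$.

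Then there are moderately many numbers $\kappa_i\ge0$ with sum $1$, and tempered functions $f_i\not\approx0$ on $\D$, such that $\sum\kappa_if_i(t)x^i$ is negligible on $\Sigma$.
\end{prop}

\begin{proof}
Let $J$ index the constant $z_j^0$, and let $a$ be the value of $z^0$ at the centre. Choose a maximal linearly independent family $m_1,\dots,m_l$ of moderate integer vectors with $m_i\cdot z^0$ constant, containing the unit vectors indexed by $J$. Then $l<n$. Complete it to a basis by unit vectors, indexed by a set $J'$.

Group the arguments outside the blocks $J$ according to the argument $\alpha(t)$ of the core to which they are $\approx$. If a group has $k$ members, the corresponding $kK$ coordinates of $y$ are Hermite interpolation data at $k$ nodes. Replace them by the coefficients of the interpolating polynomial in Newton's form. Where the nodes are distinct this is an algebraic isomorphism, linear in $y$, of norm $O(\varrho^{-O(1)})$. By (i) and (ii), the new coordinates on $\Sigma$ are negligibly close to divided differences of $h$, and hence to $h^{(r)}(\alpha(t))/r!$ for $r<kK$. Write $u$ for $(z,y,w)$ in the new coordinates. Then $u-u^0(t)$ is negligible on $\Sigma$, for a tuple $u^0$ of tempered functions on $\D$.

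Let $N$ be $\#J'$ plus the number of coordinates of $y$ outside the blocks $J$. The span of $\delta u^0$ contains the $\eta_j$ for $j\in J'$, and $N-\#J'$ forms $\omega$ of the core. These $N$ forms are independent. Indeed, if a relation involved some $\omega$, a combination of its images under $1,\nabla,\dots,\nabla^n$ would be a nontrivial relation among the $\omega$ alone. A relation among the $\eta_j$ alone is excluded by \ref{ax}. All $N$ forms are killed by $d/dt$, and $z^0$ is not. Hence there are $N+1$ coordinates $\theta$ among the $u$ such that the corresponding subtuple $\theta^0$ of $u^0$ is independent.

Let $Z$ be the set of $(s,u,x)$, with $s\in\C^l$ and $\|s\|<1$, which come from points of $W$ and satisfy
$$s_i=m_i\cdot(z-a),\qquad w^{m_i}=e^{2\pi is_i},\qquad y=\bh(z)\text{ in the blocks }J.$$
Locally, $N$ more equations cut out the set in (iii). So $\dim Z\le N+1$ at the points of $\Sigma$. The transcendental functions defining $Z$ involve only the $l<n$ variables $s$.

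Choose a negligible $\epsilon>0$ with $\|s\|\le\epsilon$ on $\Sigma$, and use the coordinates $(s,\epsilon u,\epsilon x)$. By $\BB(n-1)$ and \ref{prelim}, each $Z_k$ has moderate volume in the unit ball, and so has a quasi-parameterization of moderate size at $0$. Apply \ref{interp} with $T=D+1$ for all $k\le N+1$. The total rank of the maps $\cT$ is at most a fixed moderate multiple of $D^{N+1}$. So for some moderate $D$ there is a polynomial $P(\theta,x)$ in $N+2$ variables, of degree at most $D$ and norm $1$, which lies in all their kernels.

In the scaled coordinates $P$ has norm at most $\epsilon^{-D}$, and $\Sigma$ lies within a tempered multiple of $\epsilon$ of the origin. By \ref{interp}, $|P|$ is at most a tempered multiple of $\epsilon^{-D}\epsilon^{D+1}$ on $\Sigma$. Write $P=\sum P_i(\theta)x^i$, omitting zero terms, and take $\kappa_i=\|P_i\|$ and $f_i=P_i(\theta^0)/\kappa_i$.
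\end{proof}

\subsection{Proof of \ref{step}}

Suppose that the number of isolated points is huge. Partition $W$ into moderately many smooth moderate pieces on which the projection to $(z,y,w)$ is a submersion onto a smooth piece. At an isolated point this projection is a local isomorphism. So we may assume that there are no further coordinates. By \eqref{fe} we may also assume that $\bh$ is holomorphic on $\|z-a\|<4$.

Take generic combinations $F_2,\dots,F_n,Q$ of equations of $W$. Our points lie on one-dimensional components of the set where the $F_i$ vanish on the graph, and they are isolated zeros of $Q$ there. Fixing one variable and using $\BB(n-1)$, we see that these components have moderate area in $\|z-a\|<3$. By Lelong's bound moderately many of them meet the unit ball. So one irreducible component $\gamma$ contains a huge number of our points.

No special function vanishes identically on $\gamma$. Otherwise, as in \ref{prep}, the functional equations would give a system in $n-1$ variables, away from moderately many hyperplanes $z_j=b$. This contradicts $\BB(n-1)$, which also applies on those hyperplanes.

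Apply \ref{weier} at moderately many centres. We obtain an affine function $t$, with moderate linear part, which maps an open piece of $\gamma$ properly onto $\{|t|<4\}$ with moderate degree $\nu$, and such that $Q$ has a huge number $M$ of zeros over $|t|\le1$. We call this piece $\gamma$ again. Let $\mathcal N(t)$ be the product of the values of $Q$ on the fibre over $t$.

Fix a huge tempered integer $\Lambda\lll M$. Truncate at order $\Lambda^2$ in $t$ the monic equations of the $n-1$ coordinates orthogonal to $t$. Each point of $\gamma$ over $|t|\le3$ is then within $e^{-\Lambda}$ of one of moderately many algebraic branches $z^\alpha(t)$. These have $\Lambda^{O(1)}$ branch points in all. Choose $r\in[1,2]$ and $\epsilon=\Lambda^{-O(1)}\le1/\Lambda$ so that the annulus $r\le|t|\le r+\epsilon$ is at distance at least $20\epsilon$ from them. Let $\D$ be a disc of radius $16\epsilon$ centred in the annulus. Each $z^\alpha$ is a nonconstant arc on $\D$.

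\medskip\noindent
\emph{Claim. For each real $c$ there is a finite union $E_c$ of discs, of total radius at most $\epsilon^3$, such that no path in $\gamma$ over $\frac12\D\setminus E_c$ joins $\log|Q|=c$ to $\log|Q|=c-\Lambda$.}

\medskip
Link two branches if they are within $e^{-\sqrt\Lambda}$ on $\frac12\D$. By Cartan's lemma, unlinked branches are more than $2e^{-\Lambda}$ apart outside discs of total radius $\epsilon^4$. A path avoiding these discs follows a chain of linked branches. So it stays within $e^{-\sqrt\Lambda/2}$ of a single $z^\alpha$.

Fix $\alpha$ and prepare the system along $z^\alpha$. Apply \ref{key} to the variety given by $F_2=\dots=F_n=0$ and $x=e^{-c}Q$. For $\Sigma$ take the points of $\gamma$ over $\frac12\D$ which are within $e^{-\sqrt\Lambda/2}$ of $z^\alpha(t)$ and have $|x|\le1$. We omit the finitely many at which $\gamma$ meets another component, two arguments coincide, or $\cR$ has a pole.

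Outside discs of total radius $\epsilon^4$, all the $\log|f_i(t)|$ have a common moderate bound. If $\log|x|$ is moderate, the largest term $\kappa_if_i(t)x^i$ is not negligible, so it is within a moderate factor of another term. As in \ref{cont}, this confines $\log|x|$ to a fixed set of moderate measure. Choose a moderate negative number outside this set, and different from the values at the omitted points. Then $\log|x|$ cannot cross it. Taking the union of the discs over all $\alpha$ proves the claim.

Let $U_1(t)\le\dots\le U_\nu(t)$ be the values of $\log|Q|$ on the fibre, and let $c_i$ be a median of $U_i$ on $\frac14\D$. Remove all the sets $E_{c_i}$ and $E_{c_i+\Lambda}$, after merging them into disjoint discs. Any two remaining points of $\frac14\D$ are joined in $\frac12\D$ by a path avoiding these discs. Lift the path to all $\nu$ sheets. If $U_i\ge c$ at one end and $U_i\le c-\Lambda$ at the other, then one lift starts at or above $c$ and ends at or below $c-\Lambda$. So the claim gives $|U_i-c_i|\le\Lambda$ at all remaining points of $\frac14\D$.

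Cover the annulus by a chain of $O(1/\epsilon)$ well overlapping discs $\frac14\D$. Outside discs of total radius $o(\epsilon)$, the oscillation of $\log|\mathcal N|$ on the annulus is $\Lambda^{O(1)}$. Two concentric circles at distance at least $\epsilon/2$ avoid these discs. Jensen's formula now gives $M\le\Lambda^{O(1)}$, a contradiction. \qed

\subsection{Proof of \ref{bez}}

We return to the standard universe. Take a box with compact closure in $\{z\in\C^n:\re z_j>0\}$. Let $\cA$ be generated by the real and imaginary parts of the $z_j$, $e^{z_j}$ and $h^{(r)}(z_j)$. If $\cA$ lacked the B\'ezout property, there would be systems of a fixed shape, of degree at most $d_k\ge k$, with more than $d_k^k$ nonsingular solutions. Complexify, using the variables $z_j$, $\bar z_j$, $z_j/2\pi i$ and $\bar z_j/2\pi i$. The ultraproduct contradicts $\BB(4n)$ for $d=(d_k)$.

By \ref{khov} we may adjoin the real and imaginary parts of the $(\log\Gamma)'(z_j)$, and then those of the $\log\Gamma(z_j)$. Now
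$$1/\Gamma(\ell)=\ell(\ell+1)\cdots(\ell+m-1)\,e^{-m'}\exp\big(m'-\log\Gamma(\ell+m)\big).$$
Introduce new variables for $\ell+m$ and $m'-\log\Gamma(\ell+m)$, with $m$ and $m'$ so large that their real parts exceed $1$ near $B$. Every member of $\ff$ becomes a polynomial in the functions just considered. Finally, take $n$ generic combinations of the given equations and perturb their constant terms. This produces a nonsingular solution near each isolated point in $B$. \qed

\section{The proof of the independence theorem}

Assume $\BB(n-1)$ and $\II(n-1)$, and suppose that $\II(n)$ fails. Call the variable $z_j$ of an arc \emph{large} if its values are huge, and \emph{small} otherwise. Among all counterexamples, choose one with as many large variables as possible. After shrinking we use $z_1$ as the parameter $t$.

\subsection{Relations}

A \emph{relation} is a formal sum $\cL=\sum a_{j\beta r}\omega_{j\beta r}$, with coefficients in $\cK$, which vanishes in $\Omega$. By $\II(n-1)$ every nonzero relation involves every block. For a constant vector $v$ put $\cL(v)=\sum a_{j\beta r}v_{j\beta r}$. For a standard integer $k\ne0$, the \emph{Stokes vector} $v_{j,k}$ has entries $(2\pi ik)^re^{2\pi ik\beta}$ in the $j$th block and zeros elsewhere. We take $\cK$ to contain these entries. For a finite set $E$ of pairs $(j,k)$, let $\Omega^E\subset\Omega$ be the image of the formal sums which annihilate $v_e$ for all $e\in E$.

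\begin{lem}\label{rigid}
If a nonzero relation annihilates all $v_e$ with $e\in E$, then every $\delta z_j$ lies in $\cK\,\delta z_1+\Omega^E$.
\end{lem}

\begin{proof}
Otherwise some derivation $\partial$ kills $z_1$ and $\Omega^E$ but not $z_j$. The sums annihilating the $v_e$ are spanned by those which have constant coefficients and lie in one block. Such a sum is $\omega(f)=\delta f(z_i)-f'(z_i)\delta z_i$, where $f$ is a combination of functions $h^{(r)}(x+\beta)$. The sum $\omega(f')$ is of the same kind. As $\partial$ kills both, we find $\nabla_\partial\,\omega(f)=\partial z_i\cdot\omega(f')$.

Apply $\nabla_\partial$ repeatedly to the given relation. The order in the first block stays bounded, and the order in the $j$th block rises each time. So some combination of the results is a nonzero relation which omits the first block. This is impossible.
\end{proof}

Let $\Omega_0=\cK\,\delta z_1+\Omega^\emptyset$ and $\cK_0=\{f\in\cK:\delta f\in\Omega_0\}$. Since $\nabla\Omega_0\subset\Omega_0$, this is a differential subfield containing the constants. By \ref{rigid} it contains the $z_j$ and the $h^{(r)}(z_j+\beta)$. Writing the $\omega$ in terms of the differentials of independent functions among these, we get a nonzero relation $\cL$ with coefficients in $\cK_0$.

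\begin{lem}\label{isolate}
Let $j_0\in I\subset\{1,\dots,n\}$. Suppose that $w_{j_0}\notin\cK_0$, and that no ratio $z_i'/z_j'$ with distinct $i,j\in I$ is a standard rational in $\cK$. Then there are a standard $k\ge1$ and a relation which does not annihilate $v_{j_0,k}$, but annihilates $v_e$ for all $e$ in
$$E=\{(j,k'):j\in I,\ 0<|k'|\le k\}\setminus\{(j_0,k)\}.$$
\end{lem}

\begin{proof}
Put $\phi_{j,k}=\cL(v_{j,k})w_j^k$. Replacing $\cL$ by $\nabla\cL$ replaces $\phi_{j,k}$ by its derivative. So it suffices to find $k$ such that $\phi_{j_0,k}$ is not a combination of the $\phi_e$, $e\in E$, with constant coefficients. We can then apply to $\cL$ the Wronskian operator whose kernel is spanned by the $\phi_e$.

The nonzero $\phi_{j,k}$ have logarithmic derivatives in $\cK_0$. If such elements have no ratio in $\cK_0$, they are linearly independent over $\cK_0$: differentiate a shortest dependence. So only those $(j,k')$ with $w_j^{k'}/w_{j_0}^k\in\cK_0$ matter. Since $\delta w_{j_0}\notin\Omega_0$, these are the pairs with $k'=q_jk$, where $j$ lies in a fixed subset of $I$, the $q_j$ are fixed nonzero rationals, and $q_{j_0}=1$. It remains to find $k$ such that $\phi_{j_0,k}\ne0$ and the nonzero $\phi_{j,q_jk}$ are independent over the constants.

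The $e^{2\pi i\beta}$ with $\beta\in B_{j_0}$ are distinct in $\cK$. So $\cL(v_{j_0,k})$ is a nonzero exponential polynomial in $k$. Choose $k_0\ge1$ at which it is nonzero, and put $k=k_0+Nm$. Take $N$ so divisible that all $q_jN$ are integers and the $e^{2\pi iq_jN\beta}$ generate a torsion-free subgroup of $\cK^*$. Order this group.

Keep those $j$ for which $q_jk_0\in\Z$ and $\cL(v_{j,q_jk})$ is not identically zero in $m$. The Wronskian of the corresponding $\phi_{j,q_jk}$, divided by $\prod w_j^{q_jk}$, is an exponential polynomial in $m$. Order terms first by the group and then by degree. Its leading coefficient is the product of those of the $\cL(v_{j,q_jk})$ and the Vandermonde determinant of the $2\pi iNq_jz_j'$. This is nonzero by hypothesis. So the Wronskian is nonzero for some $m\ge0$.
\end{proof}

\subsection{Equations}

We now record finitely many equations and inequations which hold on the arc. Let $Y=(z,y)$, evaluated on the arc at $y=\bh(z)$. The order $K$ is taken so large that everything below involves only $Y$. Let
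$$D_j=\partial/\partial z_j+\sum y_{j,\beta,r+1}\,\partial/\partial y_{j\beta r},$$
and let $\partial_v$ be the derivative in the direction of a vector $v$ of the $y$-space.

Given $E$, let $\Pi$ be a constant block diagonal matrix whose rows span the linear forms of order less than $K-1$ annihilating the $v_e$. Choose a maximal independent subtuple $g$ of $(z,\Pi y)$. By \ref{nash}, each other coordinate $u$ is $\approx\phi(g)$. We call the functions $u-\phi(g)$ of $Y$ the \emph{$E$-equations}. Their gradients span all linear dependences among $\delta z$ and $\delta\Pi y$.

Suppose that some relation annihilates the $v_e$ but not $v$. Then there are $E$-equations $F^v=(F_1^v,\dots,F_n^v)$ with
\begin{equation}\label{jac}
\det(D_2F^v,\dots,D_nF^v,\partial_vF^v)\not\approx0.
\end{equation}
Indeed, suppose that $\sum_{j\ge2}b_jD_j+\tau\partial_v$ kills all $E$-equations on the arc. It defines a linear form with $\delta z_1\mapsto0$, $\delta z_j\mapsto b_j$ and $\Pi\omega\mapsto\tau\Pi v$. The relation gives $\tau=0$, and \ref{rigid} then gives $b=0$.

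We form a list $\cQ$ of functions of $Y$ which are $\approx0$ on the arc, and a list $\cP$ of functions which are not, as follows.

\begin{enumerate}
\item In each block choose a coordinate vector $v$ with $\cL(v)\ne0$, and apply \eqref{jac} with $E=\emptyset$. We may arrange that $F_i^v=F_i$ is independent of $v$ for $i\ge2$, and that $A_1=\det(D_jF_i)_{i,j\ge2}\not\approx0$. Let $A_1,\dots,A_n$ be the cofactors, so that $\sum A_jD_jF_i=0$. Then $A_j\approx A_1z_j'\not\approx0$. Put the $F^v$ in $\cQ$, and put the $A_j$ and the determinants \eqref{jac} in $\cP$.
\item For each $(I,j_0)$ satisfying the hypotheses of \ref{isolate}, fix $k$ and $E$ as there, and apply \eqref{jac} with $v=v_{j_0,k}$. Put $F^v$ in $\cQ$ and the determinant in $\cP$.
\item If $w_j\in\cK_0$, write $w_j\approx\Phi_j$, a Nash function of an independent subtuple of $Y$. Put $\Phi_j$ in $\cP$, and put $\Psi_j=\sum_iA_iD_i\Phi_j-2\pi iA_j\Phi_j$ in $\cQ$.
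\item If $i\neq j$ and $z_i'/z_j'$ is a standard rational $q$, then $z_i-qz_j\approx b$, where $b$ is huge because the arc is separated. Put $z_i-qz_j-b$ in $\cQ$.
\end{enumerate}

All these are polynomials in $Y$ and in finitely many Nash functions whose arguments are independent on the arc. Let $\Delta(Y)$ be the product of the polynomials attached to these Nash functions by \ref{cont}. Then $\Delta\not\approx0$. Shrink so that $\Delta$ and the members of $\cP$ have tempered inverses.

Choose a huge tempered $M$ such that, on the arc, the members of $\cQ$ and the vectors $\Pi v_e$ in (2) are at most $e^{-M}$, while the large variables and the constants $b$ in (4) have modulus at least $M$. Choose huge integers
$$R\lll L\lll M,$$
and a moderate $\Lambda\ge\log M$ with $\log(2+\|z\|)=o(\Lambda)$ on the arc.

\subsection{Continuation of the arc}

Let $h_{[N]}$ be the sum of the first $N$ terms of Stirling's series $x^{-1}+\frac12x^{-2}+\frac16x^{-3}+\cdots$. We have the standard estimate
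\begin{equation}\label{stir}
h_\pm^{(r)}(x)-h_{[N]}^{(r)}(x)=O(e^{-N})\qquad(|x|\ge2N,\ \pm\re x\ge-|x|/2).
\end{equation}
(For $\re x\ge0$, rotate the path by $\pm\pi/4$ in $h(x)=\int_0^\infty se^{-xs}(1-e^{-s})^{-1}ds$. The remainder is $O(N!\,|x|^{-N-1})$. Then use \eqref{fe}, \eqref{stokes} and Cauchy's inequalities.)

Define a rational approximation $\bh^*$ of $\bh$. In the large blocks replace $h$ by $h_{[R^6]}$. In the small blocks replace it by $\sum_{m<20R}(x+m)^{-2}$ plus the Taylor polynomial of order $R^6$ of $h(x+20R)$ at $0$. This has error $O(e^{-R^6})$ for $|x|\le5R$.

By the implicit function theorem, the equations $F_2=\dots=F_n=0$ at $Y^*=(z,\bh^*(z))$ have a solution negligibly close to our arc, with the same parameter $z_1$. Let $\D_0$, with centre $p_0$, be the part lying over the concentric quarter of our disc. For $\kappa=1,2,4$, let $\cU_\kappa$ be the Riemann surface obtained by continuing this solution, together with the Nash functions, along all paths on which
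\begin{equation}\label{outer}
|z_j|<\kappa R\quad(z_j\text{ small}),\qquad\kappa|z_j|>L\quad(z_j\text{ large}),
\end{equation}
and
\begin{equation}\label{inner}
\begin{gathered}
|z_j|<\kappa e^\Lambda\quad(z_j\text{ large}),\\
\kappa|z_j+\beta+m|>e^{-R^2}\quad(z_j\text{ small},\ \beta\in B_j,\ 0\le m<20R),\\
\kappa|\Delta(Y^*)|>e^{-R^3},\qquad\kappa|P(Y^*)|>e^{-R^4}\quad(P\in\cP).
\end{gathered}
\end{equation}
The words large and small continue to refer to the original arc. The $\cU_\kappa$ are connected open subsets of an algebraic curve of degree $R^{O(1)}$, each relatively compact in the next.

On $\cU_4$ we have $\|Y^*\|\le e^{O(R^2)}$. By \ref{cont}, the members of $\cP\cup\cQ$ are holomorphic within distance $e^{-R^4}$ of $Y^*$, and are bounded there by $e^{AR^3}$ with $A$ moderate. So their first and second derivatives, and the inverses of all our Jacobian matrices, are $e^{O(R^4)}$. In particular each point of $\cU_2$ is the centre of a disc in $\cU_4$ of $z_1$-radius $e^{-R^5}$, on which $z$ has negligible oscillation.

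Suppose that $\hat\bh$ is holomorphic and within $e^{-R^5}$ of $\bh^*$ on the $e^{-R^4}$-neighbourhood of $z(p)$, where $p\in\cU_4$. Then $F_2=\dots=F_n=0$ has a unique nearby solution $(\hat z,\hat\bh(\hat z))$ with $\hat z_1=z_1(p)$. Let $\hat Q(p)$ be the vector of values of the members of $\cQ$ there. It is holomorphic in $p$ and bounded by $e^{R^4}$. Changing $\hat\bh$ by $\epsilon$ changes $\hat z$ and $\hat Q$ by at most $e^{O(R^4)}\epsilon$. We write $z^\sharp,Q^\sharp$ or $z_\sigma,Q_\sigma$ when $\hat\bh$ is called $\bh^\sharp$ or $\bh_\sigma$.

\begin{lem}\label{exit}
There are an index $j$ and a disc $\D_1\subset\cU_2$ with coordinate $z_j$, centre $p_1$ and radius $R^{-O(1)}|z_j(p_1)|$, with the following properties. We have $|z_j(p_1)|=R$ if $z_j$ is small, and $|z_j(p_1)|=L$ if $z_j$ is large. The harmonic measure in $\cU_2$ of each of $\D_0$, $\D_1$ is at least $R^{-O(1)}$ on the other.
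\end{lem}

\begin{proof}
Run Brownian motion from $p_0$ until it leaves $\cU_1$. The logarithms of the moduli in \eqref{inner} are harmonic. For large $z_j$, $\log|z_j|$ is positive and starts at $o(\Lambda)$. The others start at or above a moderate value, and are bounded above by $O(\log R)$, $AR^2$ and $AR^3$ respectively, with $A$ moderate. By Markov's inequality, the probability of leaving through \eqref{inner} is $o(1)$.

So, for some $j$, the motion leaves through the $j$th condition in \eqref{outer} with probability at least $1/2n$. Put $\vartheta=z_j/R$ or $\vartheta=L/z_j$, as appropriate. It maps $\cU_1$ into the unit disc, and $\vartheta(p_0)=o(1)$. By conformal invariance, its distribution on these exits is at most twice the uniform measure on the circle.

Consider the critical values of $\vartheta$ on the complete nonsingular curve, and its values at the zeros and poles of the functions in \eqref{outer} and \eqref{inner}. There are $R^{O(1)}$ of them. With probability at least $1/4n$ we have an exit of the above kind at distance at least $R^{-O(1)}$ from all of them. On a $\vartheta$-disc avoiding these values, the argument of each function has oscillation $R^{O(1)}$, by B\'ezout's theorem. Hence its logarithmic derivative is $R^{O(1)}$ near the exit point. So such an exit point is the centre of a disc of the stated size whose double lies in $\cU_2$.

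These exit points are covered by $R^{O(1)}$ such discs, since $\vartheta$ has degree $R^{O(1)}$. One of them, $\D_1$, is hit with probability at least $R^{-O(1)}$. The Green function of $\cU_2$ with pole $p_1$ is at least $\log2$ on $\D_1$, so it is at least $R^{-O(1)}$ at $p_0$. By symmetry, the Green function with pole $p_0$ is at least $R^{-O(1)}$ at $p_1$. This function is at most $\log(4e^\Lambda/|z_1-z_1(p_0)|)$, which is moderate on $\partial\D_0$. So the harmonic measure of $\D_0$ at $p_1$ is at least $R^{-O(1)}$. Harnack's inequality completes the proof.
\end{proof}

We derive a contradiction in each of the two cases of the lemma.

\subsection{The case of a small variable}

Let $\bh^\sharp$ use $h$ in the small blocks and $h_{[N]}$, with $N=[L/10]$, in the large ones. Then $z^\sharp$ and $Q^\sharp$ are holomorphic on $\cU_2$, and $\|Q^\sharp\|\le e^{-L/20}$ on $\D_0$. By the two constants theorem, $\|Q^\sharp\|\le e^{-\sqrt L}$ on $\D_1$. A special function of $z^\sharp$ is tempered on $\cU_2$ and is not negligible on $\D_0$. By the same theorem, its supremum on $\D_1$ is at least $e^{-R^{O(1)}}$.

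Shrink $\D_1$ so that $z^\sharp$ has oscillation at most $1$, and call the resulting arc $z^0(t)$. Its $j$th coordinate is nonconstant and huge. Choose signs $\sigma_i$ with $\sigma_i\re z_i^0\ge-1$ in the large blocks, and $\sigma_i=+$ in the others. By \eqref{stir}, $\bh_\sigma-\bh^\sharp=O(e^{-N})$ near this arc.

Prepare $\bh_\sigma$ along $z^0$ by \ref{prep}. The core either has fewer than $n$ variables, or has more large variables than our counterexample. In both cases its forms $\omega$ are independent.

Let $v$ be the coordinate vector chosen in the $j$th block in (1). For each $t$ and each $|x|\le1$, solve
\begin{equation}\label{pert}
F_1^v=xe^{-L^{1/3}},\qquad F_2=\dots=F_n=0
\end{equation}
at $(z,\bh_\sigma(z)+\tau v)$, with $z_1=z_1^0(t)$. By \eqref{jac} and \eqref{inner}, there is a solution with $\|z-z^0(t)\|$ and $|\tau|$ at most $e^{-L^{1/4}}$.

Choose a standard $\tilde v$ in the $j$th block with $\mathsf A\tilde v=v$, and put $\tilde y=\tilde\bh(\tilde z)+\tau\tilde v$. Let $W$ be given by \eqref{pert} after the substitution $y=\mathsf A\tilde y+\cR$, with each Nash function replaced by its minimal equation and denominators cleared. Since $\Delta\ne0$, this introduces no other branch near our points, away from the poles of $\cR$.

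By Cartan's lemma there is a set of $t$ of non-negligible area on which our points avoid those poles and the arguments are at mutual distance at least $e^{-R^{O(1)}}$. For these $t$ and all $|x|\le1$, conditions (i) and (ii) of \ref{key} hold. Condition (iii) holds because $A_1\neq0$. Thus $\sum\kappa_if_i(t)x^i$ is negligible for these $t$ and all $|x|\le1$. Hence every $\kappa_if_i\approx0$, a contradiction.

\subsection{The case of a large variable}

Put
$$\mu=\Big(\sum_{z_j\text{ large}}|z_j|^{-2}\Big)^{-1/2}.$$
Let $G$ be the harmonic measure of $\D_0$ in $\cU_2$, extended continuously by $1$ on $\D_0$ and by $0$ outside $\cU_2$. We have $\mu(p_1)\le L$ and $G(p_1)\ge R^{-O(1)}$. Since $R\lll L$, there is an infinitesimal $\epsilon>0$ with $G(p_1)^{-1/\epsilon}\le L$.

Let $V$ be the largest multiple of $G^{1/\epsilon}$ with $V\le\mu$. Then $V\le L^2$, and $V$ is subharmonic outside $\overline{\D_0}$. There is a point $p\in\cU_2$ where $V=\mu$. Put $\mu_0=\mu(p)$, so that $L/2n\le\mu_0\le L^2$. On $2\D_0$ we have $\mu\ge M/2n$.

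\medskip\noindent
\emph{Step 1: a first estimate.} From now on the small blocks always use $h$. Call signs $\sigma$ \emph{natural} at a point if $\sigma_j\re z_j\ge0$ there for all large $z_j$. Let $u$ be the maximum of $\log\|Q_\sigma\|$ over the natural signs. It is upper semicontinuous. We claim that
\begin{equation}\label{first}
u\le-V+2R^4.
\end{equation}
On $2\D_0$ we have $u\le-M/2$, and everywhere $u\le R^4$. So if \eqref{first} fails, the function $u+V+e^{-2\Lambda}|z_1|^2$ attains a maximum over $\cU_4$, greater than $2R^4$, at some $p'\in\cU_2\setminus2\D_0$.

Let $\sigma$ realize $u(p')$. The function $\log\|Q_\sigma\|+V$ is subharmonic on the disc of $z_1$-radius $e^{-R^5}$ about $p'$. So at some point of its boundary, $\log\|Q_\sigma\|+V+e^{-2\Lambda}|z_1|^2$ exceeds the maximum by at least $e^{-2\Lambda-2R^5}$. At that point $\|Q_\sigma\|\ge e^{-\mu}$. To make $\sigma$ natural there, we change only signs of variables with $|\re z_j|\le1$. By \eqref{stokes} this changes $Q_\sigma$ by at most $e^{-3\mu}$, and hence $\log\|Q_\sigma\|$ by $O(e^{-2\mu})$. This contradicts maximality.

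\medskip\noindent
\emph{Step 2: the curve is almost a cone near $p$.} Let $\xi$ be the vector of the $\mu_0/z_j$ with $z_j$ large. Then $\|\xi\|=\mu_0/\mu$. Put $\ell=\langle\xi,\xi(p)\rangle$, a holomorphic function with $\ell(p)=1$ and $|\ell|\le\|\xi\|$. Call a point \emph{good} if
$$V>\mu/2\qquad\text{and}\qquad\log(\|\xi\|/|\ell|)<\sqrt\epsilon.$$
Good points lie in $\cU_2$.

Fix a standard $T\ge4$. Run Brownian motion from $p$ until it meets a point which is not good, or leaves the \emph{window} $1/2T<\|\xi\|<2T$. It does not reach $\D_0$. So at the stopping time $\mathbb E[G/G(p)]=1$ and $\mathbb E\log|\ell|\ge0$. Since $\|\xi\|^{-\epsilon}=1-\epsilon\log\|\xi\|+O(\epsilon^2)$ in the window,
$$\mathbb E\Big[\Big(\|\xi\|^{-\epsilon}-\frac G{G(p)}\Big)+\epsilon\log\frac{\|\xi\|}{|\ell|}\Big]\le O(\epsilon^2).$$
The first term inside the expectation equals $\|\xi\|^{-\epsilon}(1-(V/\mu)^\epsilon)$. So both terms are nonnegative, and their sum is at least $\epsilon^{3/2}$ at a point which is not good. Therefore, with probability $1-o(1)$, the motion stays good until it leaves the window.

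Let $I$ be the set of $j$ for which $\xi_j(p)$ has a nonzero standard part, and call this standard part $1/\lambda_j$. Put $\zeta=1/\ell$. At good points of the window $\xi=\ell\,\xi(p)+o(1)$, so
\begin{equation}\label{cone}
z_j=\mu_0\zeta\,(\lambda_j+o(1))\qquad(j\in I),
\end{equation}
and $|z_j|/\mu_0$ is infinite for the other large variables. Along the motion, $\zeta$ is a time changed planar Brownian motion. Choose $j_0\in I$ with $|\lambda_{j_0}|$ minimal.

\medskip\noindent
\emph{Step 3: Lemma \ref{isolate} applies to $(I,j_0)$.} Suppose that $z_i'/z_j'$ is a standard rational for distinct $i,j\in I$. By \eqref{first}, the function $z_i-qz_j-b$ of (4) is negligible at $p$. But $z_i$ and $z_j$ are $O(L^2)$ there, and $|b|\ge M$.

Suppose that $w_{j_0}\in\cK_0$, and let $\Phi,\Psi$ be the functions of (3), evaluated at $Y^*$. The field $\sum A_jD_j$ is tangent to our curve, so
$$\frac{d\log\Phi}{dz_{j_0}}=2\pi i+\frac{\Psi}{A_{j_0}\Phi}.$$
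At good points $|\Psi|\le e^{-R^5/2}$, by \eqref{first}. Hence $|d\log\Phi|\ge|dz_{j_0}|$ there. Comparing quadratic variations for the motion of Step 2, we find that the variance of $\log|\Phi|$ at the stopping time is at least half that of $z_{j_0}$. By \eqref{cone} the latter is at least a standard positive multiple of $\mu_0^2$. But $|\log|\Phi||\le2R^4$ on $\cU_2$, a contradiction.

Let $k$, $E$, $\Pi$, $v=v_{j_0,k}$ and $F^v$ be the data chosen for $(I,j_0)$ in (2). They do not depend on $T$. Below, $c$ and $C$ denote positive standard constants independent of $T$.

\medskip\noindent
\emph{Step 4: Watson's argument.} Measure $\arg\zeta$ from the ray on which $\lambda_{j_0}\zeta$ is positive imaginary. By Step 2 and the strong Markov property, there is a good point $p'$ with $|\arg\zeta|\le\pi/4$ and $1/2\le|\zeta|\le2$, from which the motion again stays good until it leaves the window, with probability $1-o(1)$.

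The poles of $h_{\pm}$ lie on the half-axis $\pm x\le1$. Accordingly, a sign $\sigma_j$ for $j\in I$ determines a \emph{polar ray} $\sigma_j\lambda_j\zeta<0$. If $\lambda_j/\lambda_{j_0}$ is not real, choose $\sigma_j=\sigma_j'$ so that this ray has $|\arg\zeta|>\pi/2$. If it is real, choose $\sigma_j$ and $\sigma'_j$ so that the rays are $\arg\zeta=\pi/2$ and $\arg\zeta=-\pi/2$ respectively. For the large variables outside $I$, let both $\bh_\sigma$ and $\bh_{\sigma'}$ use $h_{[N]}$ with $N=[T\mu_0]$.

There is a closed sector of standard opening $\theta>\pi$ which avoids the polar rays of $\sigma$ and contains $|\arg\zeta|\le\pi/3$. At good points in this sector with $1/T\le|\zeta|\le T$, formulas \eqref{stokes} and \eqref{stir} show that $\bh_\sigma$ is within $e^{-c\mu}$ of a natural determination. So $Q_\sigma$ is holomorphic there, and \eqref{first} gives $\log\|Q_\sigma\|\le-c\mu$.

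The motion from $p'$ stays good and leaves this region through $|\zeta|=T$ with probability at least $cT^{-\pi/\theta}$. As $\log\|Q_\sigma\|$ is subharmonic, we get
\begin{equation}\label{watson}
\log\|Q_\sigma(p')\|\le-cT^{1-\pi/\theta}\mu_0.
\end{equation}
The same holds for $\sigma'$.

\medskip\noindent
\emph{Step 5: the Stokes jump.} The difference $\bh_{\sigma'}-\bh_\sigma$ is supported in the blocks $j\in I$ with $\lambda_j/\lambda_{j_0}$ real. By \eqref{stokes}, in such a block it equals
$$\pm4\pi^2\sum_{k'\im z_j>0}|k'|\,e^{2\pi ik'z_j}\,v_{j,k'}.$$
At $p'$ we have $c\mu_0\le\im z_{j_0}\le C\mu_0$. By the choice of $j_0$, we also have $|\im z_j|\ge(1-o(1))\im z_{j_0}$ in these blocks. Up to $O(e^{-M})$, the matrix $\Pi$ kills every term with $|k'|\le k$ except the one indexed by $(j_0,k)$. The terms with $|k'|>k$ are exponentially smaller than that one. Hence, at $p'$,
$$\Pi(\bh_{\sigma'}-\bh_\sigma)(z_{\sigma'})=\tau\big(\Pi v+O(e^{-c\mu_0})\big),\qquad e^{-C\mu_0}\le|\tau|\le e^{-c\mu_0}.$$

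The vector $z_{\sigma'}-z_\sigma$ has first coordinate zero and norm at most $e^{-c\mu_0}$. Let $b$ consist of its other coordinates and $\tau$. The equations $F^v$ depend on $y$ only through $\Pi y$. By Taylor's formula, their values at the two solutions differ by
$$\mathsf Jb+O(e^{-c\mu_0}\|b\|),$$
where $\mathsf J$ is the matrix in \eqref{jac}. Since $\|\mathsf J^{-1}\|\le e^{O(R^4)}$, this difference has norm at least $e^{-2C\mu_0}$. But $F^v$ belongs to $\cQ$, so for large $T$ this contradicts \eqref{watson}. This completes the proof of \ref{indep}. \qed

\end{document}
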